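# The Lichnerowicz conjecture for equiregular sub-Riemannian manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an equiregular sub-Riemannian manifold with essential conformal group is conformally diffeomorphic to a Carnot group or to the sphere at infinity of a rank one symmetric space. There is no restriction on the step or on the tangent cones, and no compactness or completeness assumption. The proof uses the horizontal $Q$-harmonic coordinates of Capogna, Citti, Le Donne and Ottazzi, which we construct without their regularity hypothesis. As a by-product we prove their conjecture that 1-quasiconformal maps between equiregular manifolds are smooth.

## 1. Introduction

A *sub-Riemannian manifold* $(M,H,g)$ is a connected smooth manifold without boundary, of dimension $n\ge2$, with a bracket generating subbundle $H\subset TM$ and a smooth inner product $g$ on $H$. It is *equiregular* if, for each $j$, the brackets of length at most $j$ span a subbundle. We assume equiregularity throughout, except in the final remark.

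A diffeomorphism $f:M\to M'$ is *conformal* if $df(H)=H'$ and $f^*g'=\lambda^2g$ for a positive function $\lambda$. The group $\operatorname{Conf}(M)$ carries the compact-open topology. It is *essential* if it preserves no smooth metric conformal to $g$.

There are two families of essential examples.

* *Carnot groups*, with any left-invariant metric on the first layer.
* *Standard spheres*: the boundaries of the real, complex, quaternionic and octonionic hyperbolic spaces, with the conformal sub-Riemannian structure invariant under the isometry group.

The Lichnerowicz problem in this setting asks whether there are others.

**Theorem A.** *Let $M$ be an equiregular sub-Riemannian manifold. Then $\operatorname{Conf}(M)$ is a Lie group acting smoothly, and the following are equivalent.*

1. *$\operatorname{Conf}(M)$ is essential.*
2. *$\operatorname{Conf}(M)$ does not act properly on $M$.*
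3. *$M$ is conformally diffeomorphic to a Carnot group or to a standard sphere.*

*In particular, the conformal group of a compact $M$ is compact unless $M$ is a standard sphere.*

Section 6 extends the classification to sub-Finsler metrics. The main analytic step gives a second result. A quasiconformal homeomorphism is *1-quasiconformal* if its metric dilatation equals $1$ almost everywhere.

**Theorem B.** *Every 1-quasiconformal homeomorphism between equiregular sub-Riemannian manifolds of the same Hausdorff dimension is a $C^\infty$ conformal diffeomorphism.*

### Previous results

For Riemannian manifolds, Theorem A is Lichnerowicz's conjecture. It is due to Lelong-Ferrand [F1] and Obata [Ob] in the compact case, and to Ferrand [F2] and Schoen [Sc] in general. Schoen also treated strictly pseudoconvex CR manifolds. The most general result we know is that of Frances [Fr], complemented by Alt [Al]. It covers the regular parabolic geometries of rank one, including quaternionic and octonionic contact structures. Cowling and Ottazzi [CO] classified conformal maps between domains of a Carnot group.

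In these results, either the manifold is flat from the outset, or all its tangent cones are isometric to the Iwasawa group of a rank one simple Lie group. They do not cover a general metric on a contact distribution of dimension at least five, or curved structures of step at least three. In Theorem A even the isomorphism type of the tangent cone may vary from point to point.

Theorem B was known for Riemannian manifolds (see [LS]), Carnot groups [CC], and contact manifolds [CCLO]. It is conjectured in [CCLO], where it is reduced to a regularity theory for all $Q$-harmonic functions. Citti and Mukherjee [CM] established $C^{1,\alpha}$ regularity in step two. We neither prove nor use such a theory in higher step.

### Method

The key idea of [CCLO], which builds on [CC, LS], is to pull back horizontal $Q$-harmonic coordinates and then propagate regularity from the horizontal components to the others. We show that this requires regularity only for solutions close to a nonconstant linear function. Section 3 proves that regularity in every step, by a blow-up argument in the spirit of Evans [Ev] and Savin [Sa].

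For Theorem A we combine this with capacity arguments of the kind introduced by Ferrand. Smoothness is used twice. It turns rescaled limits of conformal maps into conformal charts. It also shows that the dilations in such a chart are smooth at the point at infinity.

## 2. Preliminaries

Let $m$ be the rank of $H$, $d$ the Carnot–Carathéodory distance, $B(x,r)$ its open balls, and $Q\ge2$ the Hausdorff dimension. Let $\nabla$ be the horizontal gradient and $\mu$ a smooth positive measure.

### 2.1. Standard facts

Near $p_0\in M$, extend an orthonormal frame $X=(X_1,\dots,X_m)$ by brackets to an adapted frame $X_1,\dots,X_n$ with weights $\omega_i$. On $\mathbb R^n$ put $\delta_rx=(r^{\omega_i}x_i)_i$ and $x'=(x_1,\dots,x_m)$. Let $\mathbb B$ be the Euclidean unit ball and $\mathbb B_r=\delta_r\mathbb B$. Define
$$\Phi_{p,r}(x)=\exp\Big(\sum r^{\omega_i}x_iX_i\Big)(p),$$
$$X^{p,r}=r\,\Phi_{p,r}^*X,\qquad \mu^{p,r}=r^{-Q}\Phi_{p,r}^*\mu,\qquad d^{p,r}=r^{-1}\Phi_{p,r}^*d .$$
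These are defined on any given compact set once $r$ is small.

**(F1) Tangent cones** [Be, Je, NSW, ALN]. The fields $X^{p,r}$ and the densities of $\mu^{p,r}$ extend smoothly in $(p,r,x)$ to $r=0$. There they give the horizontal frame and a Haar measure of a Carnot group $G_p$, in exponential coordinates. As $(p,r)\to(p_0,0)$, we have $d^{p,r}\to d^{p_0,0}$ locally uniformly. For $p$ near $p_0$ and small $r$,
$$B(p,r/C)\subset\Phi_{p,r}(\mathbb B)\subset B(p,Cr).$$

**(F2) Volume and Poincaré inequalities** [NSW, Jer]. For compact $K\subset M$ there are $r_K,C>0$ with the following property. For $x\in K$ and $r\le r_K$, the ball $B=B(x,r)$ is relatively compact, $C^{-1}r^Q\le\mu(B)\le Cr^Q$, and
$$\int_B|v-v_B|^q\,d\mu\le Cr^q\int_B|\nabla v|^q\,d\mu\qquad(q=2,Q).$$
Here $v_B$ is the mean of $v$ on $B$.

**(F3) Hypoellipticity** [Hö]. A sum of squares of bracket generating vector fields is hypoelliptic.

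**(F4) Quasisymmetric maps.** Let $\eta$ be a homeomorphism of $[0,\infty)$. An embedding is $\eta$-quasisymmetric if $d(x,y)\le t\,d(x,z)$ implies $d(fx,fy)\le\eta(t)\,d(fx,fz)$. For an embedding of a connected doubling space into a doubling space, this condition for $t=1$ implies quasisymmetry, quantitatively [He, Theorem 10.19]. A quasisymmetric homeomorphism between Carnot groups of dimension at least two is Pansu differentiable almost everywhere, and its differential is a graded isomorphism [Pa].

### 2.2. Energy-preserving maps

Let $\mathcal W(U)$ consist of the continuous functions on $U$ whose distributional horizontal gradient is in $L^Q_{\rm loc}$. Mollification approximates them by smooth functions, locally uniformly and with gradients converging in $L^Q_{\rm loc}$. Put
$$\mathcal E(v;E)=\int_E|\nabla v|^Q\,d\mu,$$
and write $\mathcal E(v)$ for the total energy.

Let $f$ be a homeomorphism between open subsets of manifolds with the same $Q$. We say that $f$ *preserves energy* if, for each open $U'$ in its range, composition with $f$ is a bijection $\mathcal W(U')\to\mathcal W(f^{-1}U')$ and
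$$\mathcal E(v\circ f;f^{-1}E)=\mathcal E(v;E)\qquad\text{for all Borel }E\subset U'.\tag{1}$$

The charts $\Phi_{p,r}$ preserve energy when their domains carry $X^{p,r}$ and $\mu^{p,r}$. Conformal diffeomorphisms preserve energy for the Popp measures, which are smooth and scale by $\lambda^Q$. So do 1-quasiconformal maps, by [CCLO, Theorem 1.3] applied to the map and its inverse.

Put $\mathsf a(\xi)=|\xi|^{Q-2}\xi$ and $Lu=\operatorname{div}_\mu\big(\sum\mathsf a_i(Xu)X_i\big)$. A weak solution of $Lu=0$ in the horizontal Sobolev space $W^{1,Q}_{\rm loc}$ is *$Q$-harmonic*. Differentiating (1) along $v+t\,\phi\circ f^{-1}$, for a test function $\phi$, gives the *morphism property*: if $v\in\mathcal W$ is $Q$-harmonic, then so is $v\circ f$.

**Lemma 1.** *Let $F_j$ be energy-preserving embeddings, defined for large $j$ on each relatively compact open subset of $\Omega$. Allow the frames and measures on source and target to depend on $j$ and to converge in $C^\infty_{\rm loc}$. If $F_j\to F$ locally uniformly and $F$ is injective, then $F:\Omega\to F(\Omega)$ preserves energy for the limit structures.*

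*Proof.* By invariance of domain and stability of the local degree, $F(\Omega)$ is open and $F_j^{-1}\to F^{-1}$ locally uniformly there.

Take relatively compact open sets $U,U'$ with $F(\overline U)\subset U'$, and let $v$ be smooth near $\overline{U'}$. For large $j$, the energies for the $j$-th structures satisfy $\mathcal E_j(v\circ F_j;U)\le\mathcal E_j(v;U')$. The gradients of $v\circ F_j$ converge in distributions, so lower semicontinuity gives $\mathcal E(v\circ F;U)\le\mathcal E(v;U')$.

Approximation extends this to $v\in\mathcal W$. Regularity of measures then gives the inequality $\le$ in (1). The same argument for the inverses gives equality. ∎

### 2.3. Capacity and quasisymmetry

The next two lemmas are local versions of results of Heinonen and Koskela [HK]. We prove them because we need uniform constants.

For $x\in K$ and $2r\le R\le r_K$, truncate $\log(R/d(x,\cdot))/\log(R/r)$ between $0$ and $1$. By (F2), the resulting function satisfies
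$$v=1\text{ on }\overline B(x,r),\qquad v=0\text{ off }B(x,R),\qquad \mathcal E(v)\le C(\log(R/r))^{1-Q}.\tag{2}$$

**Lemma 2.** *Let $K\subset M$ be compact. After decreasing $r_K$, for every $A\ge1$ there is $c(K,A)>0$ with the following property. Let $r\le r_K$, and let $x,y$ be joined in $K$ by a horizontal curve of length at most $Ar$. Let $E\ni x$ and $E'\ni y$ be connected sets with $E\not\subset B(x,r)$ and $E'\not\subset B(y,r)$. If $v\in\mathcal W(M)$ equals $1$ on $E$ and $0$ on $E'$, then $\mathcal E(v)\ge c(K,A)$.*

*Proof.* Suppose $e=\mathcal E(v)<\infty$. Push the measure $|\nabla v|^Q\mu$ forward to $\mathbb R$ by $d(x,\cdot)$. The weak type maximal inequality gives $\sigma\in(0,r)$ such that every interval $(\sigma-t,\sigma+t)$ has mass at most $Cet/r$.

Choose $z\in E$ with $d(x,z)=\sigma$. Then $\mathcal E(v;B(z,t))\le Cet/r$. By (F2),
$$|v_{B(z,t)}-v_{B(z,t/2)}|\le C(et/r)^{1/Q}\qquad(t\le r).$$
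Summing over dyadic $t$ gives $|1-v_{B(z,r)}|\le Ce^{1/Q}$. Likewise $|v_{B(z',r)}|\le Ce^{1/Q}$ for some $z'\in B(y,r)$.

By (F2), the means over two balls of radius $r$ whose centres are at most $r$ apart differ by at most $Ce^{1/Q}$. Chaining along the curve gives $1\le CAe^{1/Q}$. ∎

**Lemma 3.** *Given $p\in M$ and $p'\in M'$, there are $R_0>0$, $\Lambda\ge1$ and $\eta$ with the following property. If $f:\Omega\to\Omega'$ preserves energy, where $\Omega\subset B(p,R_0)$ and $\Omega'\subset B(p',R_0)$, then $f$ is $\eta$-quasisymmetric on $B(x,r)$ whenever $B(x,\Lambda r)\subset\Omega$.*

*Proof.* Take $R_0$ so small that the preceding estimates apply in the balls of radius $20R_0$ about $p$ and $p'$, and these balls are relatively compact proper subsets. We claim that for a large constant $\Lambda_0$, whenever $B(x,\Lambda_0r)\subset\Omega$ there is $l>0$ with
$$f(\overline B(x,r))\subset B(fx,l)\subset f(B(x,\Lambda_0r)).\tag{3}$$

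By (F1) there is a coordinate ball $D$ with $B(x,\Lambda_0r/C)\subset D\Subset B(x,\Lambda_0r)$. Its boundary is connected, so $E'=M'\setminus f(D)$ is connected. Let $l=\operatorname{dist}(fx,E')\le2R_0$, attained at $y\in E'$. Then $E'\not\subset B(y,l)$, and the second inclusion in (3) holds.

Take a cutoff $v$ as in (2), equal to $1$ on $\overline B(x,r)$ and compactly supported in $D$. Extend $v\circ f^{-1}$ by zero. If the first inclusion failed, Lemma 2 with radius $l$ and $A=2$ would bound its energy below. This contradicts (2) for large $\Lambda_0$. Thus (3) holds, and we may assume it holds for $f^{-1}$ too.

Now suppose $0<d(x,y)\le d(x,z)=r$ and $B(x,\Lambda_0r)\subset\Omega$. Put $\rho=d(fx,fy)$. By (3), $B(fx,\rho)\subset\Omega'$. By (3) for $f^{-1}$, there is $l'$ with
$$f^{-1}\big(\overline B(fx,\rho/\Lambda_0)\big)\subset B(x,l')\subset f^{-1}\big(B(fx,\rho)\big).$$
The last set omits $y$, so $l'\le r$. Hence the first set omits $z$, that is, $d(fx,fy)\le\Lambda_0\,d(fx,fz)$. Take $\Lambda=2\Lambda_0+1$ and apply (F4). ∎

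We use Lemma 3 together with the following form of the Arzelà–Ascoli theorem.

**(AA)** Suppose $F_j$ are $\eta$-quasisymmetric, for locally uniformly converging source distances and for target distances $d^{p_j,s_j}$, where $(p_j,s_j)\to(p_0,0)$. Suppose $F_j(x_0)=0$ and $d^{p_j,s_j}(0,F_jx_1)=1$ for fixed $x_0\ne x_1$. Then a subsequence converges locally uniformly to an $\eta$-quasisymmetric embedding into $G_{p_0}$.

Indeed, quasisymmetry and (F1) give local boundedness and equicontinuity. The limit is nonconstant and satisfies the quasisymmetry inequality, so it is injective.

## 3. Almost linear $Q$-harmonic functions are smooth

Write $u_{p,r}=r^{-1}u\circ\Phi_{p,r}$.

**Theorem 4.** *Let $p_0\in M$, $\xi_0\in\mathbb R^m\setminus\{0\}$ and $\tau>0$. There is $\varepsilon_0>0$ with the following property. Suppose $r\le\varepsilon_0$, the function $u$ is $Q$-harmonic on $\Phi_{p_0,r}(\mathbb B_2)$, and*
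$$\|u_{p_0,r}-\xi_0\cdot x'\|_{L^Q(\mathbb B)}\le\varepsilon_0.$$
*Then $u$ is $C^\infty$ near $p_0$, and $|Xu(p_0)-\xi_0|\le\tau$.*

We approximate $u$ at all scales by polynomials that solve the equation to high order.

Let $[\alpha]=\sum\omega_i\alpha_i$. Let $\mathcal P_k$ be the span of the monomials $x^\alpha$ with $[\alpha]\le k$, normed by the largest absolute value of a coefficient. Let $J_kh\in\mathcal P_k$ be the weighted Taylor polynomial of $h$ at $0$. Put
$$\Sigma_\theta h=\theta^{-1}h\circ\delta_\theta,\qquad V(\zeta)=|\zeta|^2+|\zeta|^Q .$$
The operator $L^{p,r}$ built from $X^{p,r}$ and $\mu^{p,r}$ satisfies
$$L^{p,\theta r}\Sigma_\theta h=\theta\,(L^{p,r}h)\circ\delta_\theta.\tag{4}$$

Fix $k\ge2$. Consider a weak solution $w$ of $L^{p,r}w=0$ in $\mathbb B$, a number $\rho>0$, and a polynomial
$$P=c+\xi\cdot x'+\sum_{2\le[\alpha]\le k}c_\alpha x^\alpha .$$
Call $(p,r,\rho,w,P)$ *$\varepsilon$-admissible* if, with $t=\rho^{k-1/2}$,
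$$d(p,p_0)\le\varepsilon,\quad\rho\le\varepsilon,\quad r\le\varepsilon\rho,\quad|\xi-\xi_0|\le\varepsilon,\quad|c_\alpha|\le\rho^{[\alpha]-1},\tag{5}$$
$$\int_{\mathbb B}V(w-P)\,dx\le t^2,\qquad\|J_{k-2}L^{p,r}P\|\le t.\tag{6}$$

**Lemma 5.** *There are $C_0,\varepsilon>0$ and $\theta\in(0,\frac14]$ with the following property. For every $\varepsilon$-admissible tuple there is $T\in\mathcal P_k$ with $\|T\|\le C_0$ such that*
$$\big(p,\ \theta r,\ \theta\rho,\ \Sigma_\theta w,\ \Sigma_\theta(P+tT)\big)$$
*satisfies (6).*

*Proof.* **Step 1: choice of $C_0$ and $\theta$.** Write $\hat X=X^{p_0,0}$. The matrix $A=D\mathsf a(\xi_0)$ is symmetric and positive definite. By (F3), the operator $\mathcal L=\sum A_{il}\hat X_i\hat X_l$ is hypoelliptic.

The space $\{h\in L^2(\mathbb B):\mathcal Lh\in\mathcal P_{k-2}\}$ is therefore a closed subspace of $L^2$ consisting of smooth functions. By the closed graph theorem and Taylor's formula, there is $C_0$ such that each $h$ in its unit ball satisfies
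$$\|J_kh\|\le C_0,\qquad\sup_{\mathbb B}|\Sigma_\theta(h-J_kh)|\le C_0\theta^k\quad(\theta\le\tfrac14).\tag{7}$$
Homogeneity of $\mathcal L$ also gives $\mathcal LJ_kh=J_{k-2}\mathcal Lh=\mathcal Lh$. Fix $\theta\le\frac14$ with $2|\mathbb B|C_0^2\theta<1$.

Suppose the lemma fails for $\varepsilon_j$-admissible tuples with $\varepsilon_j\to0$. Write $X^j,\mu^j,L^j$ for the corresponding objects, and put
$$z_j=w_j-P_j,\qquad g_j=L^jP_j.$$
We pass to subsequences freely. By (5), $X^jP_j\to\xi_0$ smoothly on $\overline{\mathbb B}$.

**Step 2: the error in the equation.** By (5), $P_j-P_j(0)=\Sigma_{\rho_j}\tilde P_j$, where $\tilde P_j$ has bounded coefficients. The gradient $X^{p_j,r_j/\rho_j}\tilde P_j$ stays away from zero on a fixed neighbourhood of $0$. There the functions $L^{p_j,r_j/\rho_j}\tilde P_j$ have uniformly bounded derivatives of each order. By (4) and Taylor's formula,
$$\sup_{\mathbb B}|g_j-J_{k-2}g_j|\le C\rho_j^k=o(t_j).$$
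Using (6), we may assume that $g_j/t_j$ and $J_{k-2}g_j/t_j$ converge uniformly to the same $g_\infty\in\mathcal P_{k-2}$.

**Step 3: an energy estimate.** For compactly supported $\phi$,
$$\int\big(\mathsf a(X^jP_j+X^jz_j)-\mathsf a(X^jP_j)\big)\cdot X^j\phi\,d\mu^j=\int g_j\phi\,d\mu^j.\tag{8}$$
Since $Q\ge2$ and $\xi_0\ne0$, for $\xi$ near $\xi_0$ and all $\zeta$ we have
$$(\mathsf a(\xi+\zeta)-\mathsf a(\xi))\cdot\zeta\ge cV(\zeta),\qquad|\mathsf a(\xi+\zeta)-\mathsf a(\xi)|\le C(|\zeta|+|\zeta|^{Q-1}).$$
Take $\phi=\chi^Qz_j$, where $\chi$ is a smooth cutoff. Young's inequality gives, for each compact $K\subset\mathbb B$,
$$\int_KV(X^jz_j)\le C_K\Big(\int_{\mathbb B}V(z_j)+\sup_{\mathbb B}|g_j|^2\Big)\le C_K't_j^2.\tag{9}$$

**Step 4: compactness.** Let $q\in\{2,Q\}$. If $h_j$ and $X^jh_j$ are bounded in $L^q_{\rm loc}(\mathbb B)$, then $(h_j)$ is precompact in $L^q_{\rm loc}(\mathbb B)$.

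To see this, cover a compact set by finitely many balls $B_i$ of $G_{p_0}$, of small radius $\sigma$, whose triples have bounded overlap. For large $j$, a $d^{p_j,r_j}$-ball lies between $B_i$ and $3B_i$. Since (F2) is scale invariant,
$$\int_{B_i}|h_j-(h_j)_{B_i}|^q\le C\sigma^q\int_{3B_i}|X^jh_j|^q.$$
Thus, on the compact set, the tail of the sequence lies within $C\sigma$ of a fixed finite-dimensional space of step functions. This proves precompactness.

By (6) and (9), it follows that $z_j/t_j\to h$ in $L^2_{\rm loc}$, where $\|h\|_{L^2(\mathbb B)}\le1$. Also $X^jz_j/t_j\to\hat Xh$ weakly in $L^2_{\rm loc}$.

If $Q>2$, the sequence $t_j^{-2/Q}z_j$ is precompact in $L^Q_{\rm loc}$ and tends to $0$ in $L^2$. Hence
$$t_j^{-2}\int_K|z_j|^Q\to0\qquad\text{if }Q>2.\tag{10}$$

**Step 5: the limit equation.** For every $\sigma>0$, all $\xi$ sufficiently near $\xi_0$, and all $\zeta$,
$$|\mathsf a(\xi+\zeta)-\mathsf a(\xi)-A\zeta|\le\sigma|\zeta|+C_\sigma V(\zeta).$$
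Divide (8) by $t_j$ and use (9). In the limit we obtain $\mathcal Lh=-g_\infty$.

Set $T=J_kh$. Then $\|T\|\le C_0$ and $\mathcal LT=-g_\infty$. By (7) and (10),
$$\limsup_j\,t_j^{-2}\int_{\mathbb B}V\big(\Sigma_\theta(z_j-t_jT)\big)\le2|\mathbb B|C_0^2\theta^{2k}<\theta^{2k-1}.$$
This gives the first inequality in (6) for the new tuple when $j$ is large.

Finally, $t_j^{-1}\big(L^j(P_j+t_jT)-g_j\big)\to\mathcal LT=-g_\infty$ smoothly. Hence $J_{k-2}L^j(P_j+t_jT)=o(t_j)$. By (4), the second inequality in (6) also holds for large $j$. This is a contradiction. ∎

*Proof of Theorem 4.* We first prove the statement with $C^N$ in place of $C^\infty$, allowing $\varepsilon_0$ to depend on $N\ge1$. Choose $k$ with $2k\ge n(n+2N+1)$, and take the constants of Lemma 5. Choose $\rho_0\le\varepsilon$ with
$$2mC_0\rho_0^{1/2}\le\min(\varepsilon,\tau,1).$$

Let $P_0=\xi_0\cdot x'$. Since $L^{p,0}P_0=0$, we have $L^{p,r}P_0=O(r)$ with all derivatives. For small $\varepsilon_0$, the tuple $(p_0,r,\rho_0,u_{p_0,r},P_0)$ is therefore admissible, with strict inequalities in (6). By continuity, $(p,r,\rho_0,u_{p,r},P_0)$ is admissible for all $p$ in a neighbourhood $U$ of $p_0$.

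Iterate Lemma 5 with $r_j=\theta^jr$ and $\rho_j=\theta^j\rho_0$. At step $j$, each component of $\xi$ and each normalized coefficient $c_\alpha/\rho_j^{[\alpha]-1}$ changes by at most $C_0\rho_j^{1/2}$. These changes sum to at most $2C_0\rho_0^{1/2}$, so (5) persists. We obtain polynomials $P_{p,j}$ satisfying (5) and (6) for all $p\in U$ and all $j$.

The functions $\pi_{p,j}=r_jP_{p,j}\circ\Phi_{p,r_j}^{-1}$ are polynomials in the unscaled exponential coordinates at $p$. Their nonconstant coefficients are bounded independently of $p$ and $j$, because $\rho_j/r_j$ is constant. By (6),
$$\int_{\Phi_{p,r_j}(\mathbb B)}|u-\pi_{p,j}|^2\le Cr_j^{2k}.$$

In a fixed chart, $\Phi_{p,r_j}(\mathbb B)$ contains the Euclidean ball of radius $cr_j^n$ about $p$. Replace $\pi_{p,j}$ by its ordinary Taylor polynomial of degree $N$. For $p\in U$ and all small $\sigma$ we get
$$\inf_{\deg\pi\le N}\int_{|x-p|<\sigma}|u-\pi|^2\,dx\le C\big(\sigma^{2k/n}+\sigma^{n+2N+2}\big)\le C'\sigma^{n+2N+1}.$$
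This is Campanato's criterion [Ca] for $u\in C^{N,1/2}$ near $p_0$.

Since $u$ is $C^1$, we have $(u-u(p_0))_{p_0,r_j}\to Xu(p_0)\cdot x'$ uniformly on $\mathbb B$. The linear coefficients of $P_{p_0,j}$ thus converge to $Xu(p_0)$. This gives $|Xu(p_0)-\xi_0|\le\tau$.

Now take $N=1$ and assume, as we may, that $\tau<|\xi_0|$. Then $u$ is $C^1$ with $Xu\ne0$ near $p_0$. At every such point $p$, we have $(u-u(p))_{p,r}\to Xu(p)\cdot x'$ as $r\to0$. The $C^N$ statement applies at $p$ for every $N$, so $u$ is smooth. ∎

**Corollary 6 (horizontal $Q$-harmonic coordinates).** *Near every $p\in M$ there are smooth $Q$-harmonic functions $v_1,\dots,v_m$, vanishing at $p$, whose gradients form a frame of $H$.*

*Proof.* Let $r$ be small. Then $\operatorname{div}_{\mu^{p,r}}(x_1X_1^{p,r})\ge\frac12$ on $\mathbb B_2$. Multiplying by $|z|^Q$ and integrating by parts gives
$$\|z\|_Q\le C\|X^{p,r}z\|_Q\qquad\text{for }z\in W_0^{1,Q}(\mathbb B_2).$$
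For $i\le m$ we can therefore minimize the energy over $x_i+W^{1,Q}_0(\mathbb B_2)$. Let $x_i+z$ be the minimizer. Monotonicity of $\mathsf a$ gives
$$c\|X^{p,r}z\|_Q^Q\le\int z\,L^{p,r}x_i\,d\mu^{p,r}\le Cr\|z\|_Q.$$
Hence $\|z\|_Q\to0$ as $r\to0$. By Theorem 4, $r(x_i+z)\circ\Phi_{p,r}^{-1}$ is smooth near $p$, with gradient at $p$ as close to $X_i(p)$ as we wish. Subtract its value at $p$. ∎

## 4. Energy-preserving maps are smooth

We first identify the blow-ups. The capacity argument below follows an idea of Pansu [Pa].

**Lemma 7.** *Let $F:G\to G'$ be a quasisymmetric, energy-preserving homeomorphism of Carnot groups with Haar measures, with $F(0)=0$. If $\ell$ is a nonzero linear function of the horizontal coordinates of $G'$, then $\ell\circ F=\xi\cdot x'$ for some $\xi\ne0$.*

*Proof.* By (1), the quotient $\lambda=|\nabla(\ell\circ F)|/|\nabla\ell|$ is independent of $\ell$ almost everywhere. By (F4), at almost every $p$ the Pansu differential is therefore a similarity of ratio $\lambda(p)>0$. At such points
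$$d(Fx,Fp)/d(x,p)\to\lambda(p)\qquad\text{as }x\to p.$$

Suppose two such points satisfy $\lambda(p)<\lambda(q)$. Let $T$ be the left translation taking $Fp$ to $Fq$, and put $\psi=F^{-1}TF$. This map preserves energy, and $d(\psi x,q)/d(x,p)\to\lambda(p)/\lambda(q)$ as $x\to p$.

As $y\to\infty$, homogeneity gives $d(Ty,y)=o(d(y,0))$. Quasisymmetry of $F^{-1}$ then gives $d(\psi x,x)=o(d(x,0))$. Thus $d(\psi x,q)/d(x,p)\to1$ as $x\to\infty$.

Choose $\lambda(p)/\lambda(q)<c_1<c_2<1$. For small $r$ and large $R$,
$$\psi(\overline B(p,r))\subset\overline B(q,c_1r),\qquad\psi(G\setminus B(p,R))\subset G\setminus B(q,c_2R).$$

For $t>1$, let $\kappa(t)$ be the infimum of the energy of functions in $\mathcal W(G)$ equal to $1$ on $\overline B(0,1)$ and to $0$ off $B(0,t)$. It is finite, and it is positive by the Poincaré inequality. Translations and dilations preserve energy, so the inclusions give $\kappa(t)\le\kappa(bt)$ for $t=R/r$ and $b=c_2/c_1$.

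On the other hand, convex combinations of test functions for two adjacent rings give
$$\kappa(bt)\le(1-\sigma)^Q\kappa(t)+\sigma^Q\kappa(b)<\kappa(t)$$
for small $\sigma>0$. This contradiction shows that $\lambda$ is constant almost everywhere.

Thus $u=\ell\circ F$ is $Q$-harmonic and $|\nabla u|$ is a positive constant. It follows that $\sum X_i^2u=0$, so $u$ is smooth and Lipschitz. The functions $\Sigma_Ru$ solve the same linear equation and are uniformly bounded on $\mathbb B$. Interior estimates give $|X_iX_lu|\le C/R$ on $\mathbb B_{R/2}$. Letting $R\to\infty$ shows that $Xu$ is a nonzero constant. ∎

**Theorem 8.** *Every energy-preserving homeomorphism $f:M\to M'$ is a $C^\infty$ conformal diffeomorphism.*

By §2.2, this contains Theorem B.

*Proof.* Fix $p\in M$ and put $p'=f(p)$. Let $v_1,\dots,v_{m'}$ be given by Corollary 6 at $p'$. The functions $u_i=v_i\circ f$ are $Q$-harmonic.

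*The $u_i$ are smooth.* Take $r_j\to0$, let $e_1$ be the first coordinate vector, and put
$$s_j=d\big(p',f\Phi_{p,r_j}(e_1)\big),\qquad F_j=\Phi_{p',s_j}^{-1}\circ f\circ\Phi_{p,r_j}.$$
By Lemma 3 and (AA), a subsequence converges to a quasisymmetric embedding $F:G_p\to G_{p'}$. This map is open and proper, hence onto. It preserves energy by Lemma 1.

By Lemma 7, locally uniformly,
$$\Big(\frac{r_j}{s_j}u_i\Big)_{p,r_j}=(v_i)_{p',s_j}\circ F_j\longrightarrow\xi_i\cdot x',\qquad\xi_i\ne0.$$
Theorem 4 applies to $(r_j/s_j)u_i$ for large $j$. Hence $u_i$ is smooth near $p$.

*Propagation of regularity.* For a smooth function $y$ near $p'$, write $\nabla y=\sum c_i\nabla v_i$ with $c_i$ smooth. We claim that
$$\nabla(y\circ f)=\sum(c_i\circ f)\nabla u_i\quad\text{almost everywhere}.\tag{11}$$
Given a point $q$ and $\sigma>0$, the function $z=y-\sum c_i(fq)v_i$ satisfies $|\nabla z|\le\sigma|\nabla v_1|$ near $fq$. By (1), $|\nabla(z\circ f)|\le\sigma|\nabla u_1|$ almost everywhere near $q$. Thus (11) holds up to $C\sigma$ near $q$. Taking countable covers and letting $\sigma\to0$ proves the claim.

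On a small fixed neighbourhood of $p$, consider the finite sums $\sum\phi_l\cdot(y_l\circ f)$ with $\phi_l$ and $y_l$ smooth. They form a $C^\infty$-module of continuous functions. By (11), this module is stable under distributional differentiation along $X_1,\dots,X_m$. It is then stable under their brackets, and hence under all smooth vector fields. All its elements are therefore smooth.

So $f$ is smooth, and likewise $f^{-1}$. Now (1) reads
$$|\nabla(y\circ f)|^Q=J_f\,\big(|\nabla y|^Q\circ f\big)$$
for all smooth $y$, where $J_f>0$ is the Jacobian. Thus $f$ preserves the cometric up to a positive factor, which means that it is conformal. ∎

## 5. Proof of Theorem A

Equip $M$ with its Popp measure. Let $\hat M=M$ if $M$ is compact, and let $\hat M=M\cup\{\infty\}$ be the one-point compactification otherwise. Fix a compatible metric $\hat d$ on $\hat M$. Equicontinuity below refers to $\hat d$.

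### 5.1. Degenerating sequences

Lemma 2 has the following consequence.

**(∗)** *For each $\delta>0$ there is $c>0$ such that $\mathcal E(v)\ge c$ whenever $v\in\mathcal W(M)$ equals $0$ on one connected set and $1$ on another, both of $\hat d$-diameter at least $\delta$.*

Indeed, all such sets meet a fixed compact set $K_0\subset M$. Points of $K_0$ are joined by horizontal curves of bounded length inside a larger compact set $K$. Apply Lemma 2 with $r\le r_K$ so small that the $r$-balls centred in $K_0$ have $\hat d$-diameter less than $\delta$.

**Lemma 9.** *Suppose a sequence $f_k\in\operatorname{Conf}(M)$ is not equicontinuous at $a\in M$. Then a subsequence converges to a constant $b\in\hat M$, uniformly off each neighbourhood of $a$. If $M$ is noncompact, then $b=\infty$ and, along this subsequence, $f_k^{-1}\to a$ locally uniformly on $M$.*

*Proof.* Pass to a subsequence for which there are $r_k\to0$ and $\delta>0$ with $\operatorname{diam}_{\hat d}f_k(B(a,r_k))\ge\delta$. We may also assume $f_k(x_0)\to b$ for some $x_0\ne a$.

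Let $D$ be a small coordinate ball about $a$. Its complement is connected. By (2), there are functions $v_k$, equal to $1$ on $B(a,r_k)$ and to $0$ off $D$, with $\mathcal E(v_k)\to0$. Applying (∗) to $v_k\circ f_k^{-1}$ gives $\operatorname{diam}_{\hat d}f_k(M\setminus D)\to0$. This proves the first assertion.

If $M$ is noncompact, the closure of $f_k(M\setminus D)$ contains $\infty$. Hence $b=\infty$, and every compact subset of $M$ eventually lies in $f_k(D)$. ∎

**Lemma 10.** *Let $f_k\in\operatorname{Conf}(M)$, and suppose that $x_k$ and $f_k(x_k)$ converge in $M$. If $(f_k)$ and $(f_k^{-1})$ are equicontinuous at every point of $M$, then a subsequence converges in $\operatorname{Conf}(M)$.*

*Proof.* Pass to locally uniform limits $f,h:M\to\hat M$ of $f_k$ and $f_k^{-1}$. The open set $\Omega=f^{-1}(M)$ is nonempty, and $h\circ f=\mathrm{id}$ on it.

Suppose $z\in M$ is a boundary point of $\Omega$. Then $f_k(z)\to\infty$. Choose $k(j)\ge j$ so large that $\phi_j=f_j^{-1}f_{k(j)}$ satisfies $\phi_j(z)\to\infty$. Since $\phi_j\to\mathrm{id}$ on $\Omega$, the sequence $(\phi_j)$ is not equicontinuous at $z$. By Lemma 9, a subsequence converges to a constant on $\Omega$. This is a contradiction.

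So $\Omega=M$, and likewise $h(M)\subset M$. Thus $f$ is a homeomorphism with inverse $h$. By Lemma 1 and Theorem 8, it is conformal. ∎

Choose three points $x_i$ with disjoint compact neighbourhoods $K_i$. The set
$$\{f\in\operatorname{Conf}(M):f^{\pm1}(x_i)\in K_i\text{ for }i=1,2,3\}$$
is a closed neighbourhood of the identity. It is equicontinuous by Lemma 9, and hence compact by Lemma 10.

A locally compact group acting continuously and effectively by smooth diffeomorphisms on a connected manifold is a Lie group, and the action is smooth (Bochner–Montgomery; see [MZ, Chapter V]). This proves the first assertion of Theorem A.

### 5.2. A contracted region is a Carnot group

**Proposition 11.** *Let $\Omega=M$ if $M$ is noncompact, and $\Omega=M\setminus\{a\}$ for some $a$ if $M$ is compact. Suppose $f_k\in\operatorname{Conf}(M)$ converge locally uniformly on $\Omega$ to a constant $b\in M$. Then $\Omega$ is conformally diffeomorphic to $G_b$.*

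*Proof.* Take $R_0,\Lambda,\eta$ from Lemma 3 with $p=p'=b$. Fix $x_0\ne x_1$ in $\Omega$, and put $b_k=f_k(x_0)$ and $s_k=d(b_k,f_kx_1)$. Set
$$\rho_k=\begin{cases}\frac12R_0&\text{if $M$ is noncompact},\\[2pt] \frac12\min\{R_0,\ d(b_k,f_ka)\}&\text{if $M$ is compact}.\end{cases}$$

*Step 1.* For every compact connected $K\subset\Omega$ containing $x_0$ and $x_1$,
$$\sigma_k:=\max_{x\in K}d(b_k,f_kx)=o(\rho_k).\tag{12}$$

Since $\sigma_k\to0$, this could fail only if $M$ is compact and $d(b_k,f_ka)\le A\sigma_k$ along a subsequence, for some $A$. Fix a small $\epsilon>0$. The connected set $f_k(B(a,\epsilon))$ has diameter bounded below, because its complement shrinks to $b$.

Apply Lemma 2 to this set and $f_k(K)$, with radius $\sigma_k$ and $k$ large. Pulling back by $f_k$, every function equal to $1$ on $B(a,\epsilon)$ and to $0$ on $K$ has energy at least some $c>0$ independent of $\epsilon$. This contradicts (2) as $\epsilon\to0$.

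*Step 2: construction of the map.* Let $B_j=B(b_j,\rho_j/\Lambda)$. By (12), every compact subset of $\Omega$ lies in $f_j^{-1}(B_j)$ for all large $j$.

Fix a large $j$. The set $f_j^{-1}(\overline B(b_j,\rho_j))$ is a compact subset of $\Omega$. For large $k$, the map $f_kf_j^{-1}$ therefore sends $B(b_j,\rho_j)\subset B(b,R_0)$ into $B(b,R_0)$. By Lemma 3 it is $\eta$-quasisymmetric on $B_j$.

By (AA) and a diagonal argument, a subsequence of $\Phi_{b_k,s_k}^{-1}\circ f_k$ converges locally uniformly to a map $F:\Omega\to G_b$. It satisfies $F(x_0)=0$ and $d(0,Fx_1)=1$. For every large $j$, the map $Ff_j^{-1}$ is $\eta$-quasisymmetric on $B_j$. In particular, $F$ is injective. By Lemma 1 and Theorem 8, it is a conformal diffeomorphism onto an open set.

*Step 3: surjectivity.* If $d(z,b_j)=\rho_j/(2\Lambda)$, quasisymmetry gives
$$1\le\eta(2\Lambda s_j/\rho_j)\,d(0,Ff_j^{-1}z).$$
By (12), $s_j/\rho_j\to0$. Hence the open sets $Ff_j^{-1}\big(B(b_j,\rho_j/(2\Lambda))\big)$ contain $0$, and their boundaries leave every bounded set. Since balls in $G_b$ are connected, $F$ is onto. ∎

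### 5.3. The implication 2 ⇒ 3

If the action is not proper, there is a sequence $f_k$ with no convergent subsequence for which some $x_k$ and $f_k(x_k)$ converge in $M$. By Lemma 10, either $(f_k)$ or $(f_k^{-1})$ fails to be equicontinuous somewhere. Lemma 9 then supplies a sequence satisfying the hypothesis of Proposition 11. If $M$ is noncompact, we are done.

Let $M$ be compact. Then $M\setminus\{a\}$ is conformally a Carnot group $G$, so $M$ is homeomorphic to $S^n$.

*Translations and dilations of $G$ extend conformally to $M$.* Such a map $f$ extends to a homeomorphism fixing $a$. For $v\in\mathcal W$ near $a$, the function $v\circ f$ is continuous and has finite energy on a punctured neighbourhood of $a$. Multiply test functions by $1-\chi$, where $\chi$ is a cutoff as in (2) whose support shrinks to $a$ and whose energy tends to zero. This shows that the distributional gradient of $v\circ f$ has no extra term at $a$. The same holds for $f^{-1}$. Thus $f$ preserves energy on $M$, and it is conformal by Theorem 8.

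*The action is 2-transitive.* Let $a'\in M$ be the identity element of $G$. The expanding dilations converge to $a$ locally uniformly on $M\setminus\{a'\}$. By Proposition 11, $M\setminus\{a'\}$ is also conformally a Carnot group, and its translations extend in the same way. The stabilizers of both $a$ and $a'$ are therefore transitive on the respective complements. It follows that $\operatorname{Conf}(M)$ is 2-transitive.

*Identification of $M$.* We use Tits' classification [Kr, Proposition 3.2 and Theorem 3.3]. If a second countable Lie group acts effectively and 2-transitively on a compact connected manifold, then its identity component $S$ has finite index, is noncompact simple and centreless, and acts transitively with parabolic stabilizer $P$. Either $S$ has real rank one, or the manifold is a projective space of rank at least two over $\mathbb R,\mathbb C,\mathbb H$ or $\mathbb O$.

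Since $M$ is a sphere, $S$ has rank one. Thus $M=S/P$ is equivariantly diffeomorphic to the boundary of a rank one symmetric space.

It remains to identify $H$ and $g$. Write $P=K_0AN$, where $A$ is the split torus and $K_0$ is its centralizer in a maximal compact subgroup. The opposite nilpotent group $\bar N$ acts simply transitively on an open cell containing the base point $o$. Hence
$$T_oM=\bar{\mathfrak n}=\mathfrak s_{-1}\oplus\mathfrak s_{-2}.$$
A nontrivial element of $A$ acts on these root spaces by distinct positive scalars, and it acts on $H_o$ by a similarity. So $H_o$ lies in one of them. Since $H$ is $\bar N$-invariant and bracket generating, $H_o=\mathfrak s_{-1}$.

The compact group $K_0$ preserves $g_o$ and is transitive on the standard unit sphere of $\mathfrak s_{-1}$. Hence $g_o$ is a multiple of the standard inner product. By $S$-invariance, $M$ is a standard sphere.

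### 5.4. The remaining implications

*3 ⇒ 1.* Each model has a dilation with a fixed point at which the conformal factor is not $1$. This factor does not depend on the metric chosen in the conformal class.

*1 ⇒ 2.* A proper smooth action of a Lie group preserves a Riemannian metric $\gamma$ [Pal]. There is a unique metric conformal to $g$ whose determinant relative to $\gamma|_H$ equals $1$. This metric is smooth and invariant, so a proper action is inessential.

This proves Theorem A. ∎

## 6. Sub-Finsler metrics and sharpness

A *sub-Finsler metric* is a family of norms on $H$ that is smooth off the zero section. The following corollary extends the Finsler results of [MRTZ, MT].

**Corollary 12.** *An equiregular sub-Finsler manifold with essential conformal group is conformally diffeomorphic to a Carnot group with a left-invariant sub-Finsler metric, or to a standard sub-Riemannian sphere.*

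*Proof.* As in [MT], define $g$ by letting the squared dual norm of $\alpha\in H_x^*$ be the mean of $\alpha^2$ over the unit ball of $\|\cdot\|_x$. This metric is smooth, and the construction commutes with linear maps and rescaling. The sub-Finsler conformal group $\Gamma$ is therefore the closed subgroup of $\operatorname{Conf}(M,g)$ preserving the function $\varphi=\|\cdot\|/|\cdot|_g$ on horizontal directions. By the argument of §5.4, $\Gamma$ does not act properly. So $(M,g)$ is one of the models in Theorem A.

Suppose $M$ is a Carnot group. Its conformal maps are quasisymmetric, by Lemma 3 and rescaling. By Lemma 7, their horizontal differentials are constant in the left-invariant frame. Lemmas 9 and 10 give $f_k\in\Gamma$ converging to a point $b$. We may assume that the orthogonal parts $O_k$ of their differentials converge to some $O$. Then
$$\varphi(x,v)=\varphi(f_kx,O_kv)\to\varphi(b,Ov),$$
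so $\varphi$ is left-invariant.

Suppose $M=S/P$. The group $\Gamma\cap S$ is noncompact. The Cartan decomposition gives elements $\kappa_k\alpha_k\kappa_k'\in\Gamma$, where $\kappa_k$ and $\kappa_k'$ converge and the $\alpha_k\in A$ contract the cell $\bar N$ to $o$. Pass to the limit in
$$(\kappa_k'^{-1})^*\varphi=\alpha_k^*\kappa_k^*\varphi.$$
After moving $\varphi$ by an element of $S$, we find that it is left-invariant on this cell. By continuity it is invariant under $\bar NA$ on all of $M$. Contracting the opposite cell by $A$ shows in the same way that it is $N$-invariant. The groups $N$ and $\bar N$ generate $S$, which is transitive on horizontal directions. Hence $\varphi$ is constant. ∎

**Remark.** Equiregularity cannot be dropped from Theorem A. The complex tangent distribution of the compact hypersurface $\{|z|^4+|w|^2=1\}\subset\mathbb C^2$ is bracket generating. The classical automorphisms
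$$(z,w)\mapsto\Big(\frac{(1-t^2)^{1/4}z}{(1-tw)^{1/2}},\ \frac{w-t}{1-tw}\Big),\qquad-1<t<1,$$
are conformal for the induced metric and act non-properly. The distribution fails to be contact along $z=0$, so this manifold is not a standard sphere.

## References

[Al] J. Alt, Essential parabolic structures and their infinitesimal automorphisms, *SIGMA* 7 (2011), 039.

[ALN] G. Antonelli, E. Le Donne, S. Nicolussi Golo, Lipschitz Carnot–Carathéodory structures and their limits, *J. Dyn. Control Syst.* 29 (2023).

[Be] A. Bellaïche, The tangent space in sub-Riemannian geometry, in *Sub-Riemannian Geometry*, Progr. Math. 144, 1996.

[Ca] S. Campanato, Proprietà di una famiglia di spazi funzionali, *Ann. Scuola Norm. Sup. Pisa* 18 (1964).

[CC] L. Capogna, M. Cowling, Conformality and $Q$-harmonicity in Carnot groups, *Duke Math. J.* 135 (2006).

[CCLO] L. Capogna, G. Citti, E. Le Donne, A. Ottazzi, Conformality and $Q$-harmonicity in sub-Riemannian manifolds, *J. Math. Pures Appl.* 122 (2019); arXiv:1603.05548.

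[CM] G. Citti, S. Mukherjee, Regularity of quasi-linear equations with Hörmander vector fields of step two, *Adv. Math.* 408 (2022); arXiv:2110.04377.

[CO] M. Cowling, A. Ottazzi, Conformal maps of Carnot groups, *Ann. Acad. Sci. Fenn. Math.* 40 (2015); arXiv:1312.6423.

[Ev] L. C. Evans, Quasiconvexity and partial regularity in the calculus of variations, *Arch. Rational Mech. Anal.* 95 (1986).

[F1] J. Lelong-Ferrand, Transformations conformes et quasi-conformes des variétés riemanniennes compactes, *Mém. Acad. Roy. Belg. Cl. Sci.* 39 (1971).

[F2] J. Ferrand, The action of conformal transformations on a Riemannian manifold, *Math. Ann.* 304 (1996).

[Fr] C. Frances, Sur le groupe d'automorphismes des géométries paraboliques de rang 1, *Ann. Sci. École Norm. Sup.* 40 (2007); English version arXiv:math/0608537.

[He] J. Heinonen, *Lectures on Analysis on Metric Spaces*, Springer, 2001.

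[HK] J. Heinonen, P. Koskela, Quasiconformal maps in metric spaces with controlled geometry, *Acta Math.* 181 (1998).

[Hö] L. Hörmander, Hypoelliptic second order differential equations, *Acta Math.* 119 (1967).

[Je] F. Jean, *Control of Nonholonomic Systems: from Sub-Riemannian Geometry to Motion Planning*, Springer, 2014.

[Jer] D. Jerison, The Poincaré inequality for vector fields satisfying Hörmander's condition, *Duke Math. J.* 53 (1986).

[Kr] L. Kramer, Two-transitive Lie groups, *J. Reine Angew. Math.* 563 (2003); arXiv:math/0106108.

[LS] T. Liimatainen, M. Salo, $n$-harmonic coordinates and the regularity of conformal mappings, *Math. Res. Lett.* 21 (2014).

[MRTZ] V. Matveev, H.-B. Rademacher, M. Troyanov, A. Zeghib, Finsler conformal Lichnerowicz–Obata conjecture, *Ann. Inst. Fourier* 59 (2009).

[MT] V. Matveev, M. Troyanov, The Binet–Legendre metric in Finsler geometry, *Geom. Topol.* 16 (2012).

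[MZ] D. Montgomery, L. Zippin, *Topological Transformation Groups*, Interscience, 1955.

[NSW] A. Nagel, E. M. Stein, S. Wainger, Balls and metrics defined by vector fields I, *Acta Math.* 155 (1985).

[Ob] M. Obata, The conjectures on conformal transformations of Riemannian manifolds, *J. Differential Geom.* 6 (1971).

[Pa] P. Pansu, Métriques de Carnot–Carathéodory et quasiisométries des espaces symétriques de rang un, *Ann. of Math.* 129 (1989).

[Pal] R. Palais, On the existence of slices for actions of non-compact Lie groups, *Ann. of Math.* 73 (1961).

[Sa] O. Savin, Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* 32 (2007).

[Sc] R. Schoen, On the conformal and CR automorphism groups, *Geom. Funct. Anal.* 5 (1995).
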